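\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\def\bbe{\mathbb E}
\def\bbr{\mathbb R}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On Quotients of L\'evy Exponents and the $L^p$-Comparison of Commuting Markov Generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Every bounded quotient of two L\'evy exponents on $\bbr^d$ is shown to be a Fourier multiplier on $L^p$, $p\in(1,+\infty)$, with a norm controlled by $p$ and by the supremum of the quotient alone. No smoothness, symmetry or scaling is assumed, and the two L\'evy measures may be mutually singular. More generally, an inequality between two commuting sub-Markov generators passes from one $L^p$-space to all the others. When the dominating generator is self-adjoint, the constant has the optimal order $\max(p,p/(p-1))$. The consequences include a complete description of the inclusions between $\psi$-Bessel potential spaces, maximal regularity for non-local parabolic equations under an ellipticity condition on the symbol only, and dimension-free estimates for the operators associated with arbitrary symmetric stable measures.
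\end{abstract}

\section{Introduction}
\noindent
Riesz transforms are the model case of operators whose $L^p$-norms do not grow with the dimension. This goes back to Stein \cite{St83} in the Euclidean setting and to Meyer \cite{M84} in the Gaussian one. Other proofs and better constants are in \cite{P88,BW95,DV06}, and the Euclidean weak type endpoint was recently reached in \cite{OSS}. For generators of jump processes the picture is less complete. In \cite{M76,JMP18}, such a generator is compared with its own square field operator. In \cite{BB07,BBB11,BHV}, it is compared with the operators obtained by modulating its own L\'evy measure. Arras and Houdr\'e \cite{AH} compare a symmetric stable generator with the gradient and with a fractional gradient. As they point out, the symbols involved are too irregular for the classical multiplier theorems, and so their estimates rest on Bismut-type representation formulae.

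This paper determines exactly when one L\'evy generator controls another one on $L^p$. Let $\phi$ and $\psi$ be two L\'evy exponents on $\bbr^d$, let $p\in(1,+\infty)$ and let $p^*=\max(p,p/(p-1))$. We prove that
\begin{align}\label{eq:main}
|\phi|\le\kappa|\psi|\quad\Longrightarrow\quad \|\phi(D)f\|_p\le C\kappa\,(p^*)^4\,\|\psi(D)f\|_p,
\end{align}
where $C$ is a numerical constant. A pointwise inequality between the symbols is also necessary. When $\psi$ is real-valued, $(p^*)^4$ can be replaced by $p^*$, which is the optimal order.

A stable example shows what is at stake. Let $\alpha\in(0,2)$, let $\phi(\xi)=\|\xi\|^\alpha$ and let $\psi(\xi)=\sum_{j}|\xi_j|^\alpha$, so that $\phi\le\psi$. The L\'evy measure of $\phi$ has a density, while that of $\psi$ lives on the coordinate axes. The theorems of \cite{BB07,BBB11}, which require one measure to be dominated by the other, therefore do not apply. The quotient $\phi/\psi$ is known to be a multiplier (see \cite{Z13} for general non-degenerate stable operators), but the available proofs depend on the dimension. By \eqref{eq:main}, its norm is bounded in terms of $p$ only. Compound Poisson exponents give examples without any scaling. For every probability measure $\mu$ on $\bbr^d$, with reflection $\check\mu$,
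\begin{align*}
\|f-\check\mu*f\|_p\le C(p^*)^4\|f-\mu*f\|_p,
\end{align*}
and, if $\mu$ is centered with covariance at most the identity, then $\|f-\mu*f\|_p\le Cp^*\|\Delta f\|_p$.

The idea behind \eqref{eq:main} is to consider the family $\psi+z\phi$. For $z\ge0$, it consists of L\'evy exponents, whose imaginary powers are multipliers on every $L^q$. For small complex $z$, these powers remain bounded functions, because $|\phi|\le\kappa|\psi|$. Interpolation on a slit disc then makes them multipliers on $L^p$ for all $z$ near $0$, and differentiating at $z=0$ recovers $\phi/\psi$. Translation invariance plays no role here, and the argument applies to any two commuting sub-Markov generators. The optimal order in $p$ needs a different proof. There, a nonlinear change of variables turns a pair of functions in $L^{p}\times L^{p/(p-1)}$ into a pair of functions in $L^2$, to which the Hilbertian hypothesis can be applied.

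The paper is organized as follows. Section~\ref{sec:prelim} fixes the notations and reduces the problem to bounded generators. Section~\ref{sec:general} treats two commuting generators, and Section~\ref{sec:sym} obtains the optimal order when the dominating one is self-adjoint. Section~\ref{sec:levy} deals with L\'evy exponents, Bessel potential spaces and parabolic equations. Section~\ref{sec:stable} returns to the operators of \cite{AH}. The pointwise inequalities needed in Section~\ref{sec:sym} are proved in the Appendix.

The main results are Theorems~\ref{thm:general} and~\ref{thm:sym} in the abstract setting, and Theorems~\ref{thm:levy}, \ref{thm:products} and~\ref{thm:parabolic} in the Euclidean one. Several of the tools are classical. Interpolating between a real parameter range, where positivity is available, and a complex range, where only one norm is controlled, comes from Stein's proof of the analyticity of symmetric semigroups \cite{St70}; see also \cite{P82}. The use of imaginary powers for commuting operators originates with Dore and Venni \cite{DoV87}. Section~\ref{sec:sym} uses the Bellman function of Nazarov and Treil \cite{NT96} in the heat flow method of \cite{DV06,CD17}, and its change of variables is a two-variable analogue of the substitution $f\mapsto f^{p/2}$ in the Stroock--Varopoulos inequality \cite{V85}.

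\section{Notations and Preliminaries}\label{sec:prelim}
\noindent
Throughout, $(X,m)$ is a $\sigma$-finite measure space and $\langle f;g\rangle_m=\int fg\,dm$. The symbol $\|\cdot\|_p$ denotes both the norm of $L^p=L^p(m)$ and the corresponding operator norm. On $\bbr^d$, the Euclidean norm and inner product are $\|\cdot\|$ and $\langle\,;\rangle$. The letter $C$ stands for a numerical constant, which may change from line to line.

A \emph{sub-Markov operator} is a positivity preserving linear operator on $L^1\cap L^\infty$ which contracts both the $L^1$-norm and the $L^\infty$-norm. It extends to a contraction on each $L^p$, $p\in[1,+\infty)$, and its adjoint is again sub-Markov. We call $A$ a \emph{generator} if $(e^{-tA})_{t\ge0}$ is a semigroup of sub-Markov operators which is strongly continuous on $L^2$, and hence on each $L^p$, $p\in[1,+\infty)$. The $L^p$-domain of $A$ is denoted by $\cD_p(A)$. Two generators \emph{commute} if their semigroups do.

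A generator is \emph{elementary} if it has the form
\begin{align*}
a=\varepsilon I+\lambda(I-T),
\end{align*}
with $\varepsilon,\lambda>0$ and $T$ sub-Markov. It is then bounded on each $L^p$, its spectrum lies in $\{\re z\ge\varepsilon\}$, and $\|(s+a)^{-1}\|_p\le(s+\varepsilon)^{-1}$ for all $s\ge0$. The holomorphic functional calculus defines, consistently in $p$,
\begin{align}\label{eq:log}
\log a=\int_0^{+\infty}\left((1+s)^{-1}I-(s+a)^{-1}\right)ds,\qquad a^{w}=\exp(w\log a),\quad w\in\mathbb C.
\end{align}

Besides Stein's interpolation theorem for analytic families of operators \cite{St56}, we use the following two classical results, valid for $q\in(1,+\infty)$.
\begin{itemize}
\item \emph{Transference} (\cite{CW77}; see also \cite{Fe97,HP98}). If $(Q_t)_{t\ge0}$ is a strongly continuous semigroup of positive contractions on $L^q$ and if $k\in L^1(0,+\infty)$, then $\|\int_0^{+\infty}k(t)Q_t\,dt\|_q$ is at most the norm of the convolution with $k$ on $L^q(\bbr)$.
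\item \emph{Mihlin's theorem} (\cite[Theorem 5.2.7]{G08}). If $|h(\xi)|+|\xi h'(\xi)|\le K$ for all $\xi\in\bbr\setminus\{0\}$, then $h$ is a Fourier multiplier on $L^q(\bbr)$ of norm at most $CKq^*$.
\end{itemize}
The first lemma is a well-known consequence of these two facts.

\begin{lem}\label{lem:bip}
Let $a$ be an elementary generator. Then $\|a^{iy}\|_q\le Cq^*$, for all $q\in(1,+\infty)$ and all $y\in[-1,1]$.
\end{lem}

\begin{proof}
Let $Q_t=e^{-t\lambda(I-T)}$ and let $\delta\in(0,1]$. Then
\begin{align*}
a^{iy-\delta}=\int_0^{+\infty}k(t)Q_t\,dt,\qquad k(t)=\frac{t^{\delta-iy-1}e^{-\varepsilon t}}{\Gamma(\delta-iy)}.
\end{align*}
The Fourier transform of $k$ is $h(\xi)=(\varepsilon+i\xi)^{iy-\delta}$, which satisfies $|h(\xi)|+|\xi h'(\xi)|\le C\varepsilon^{-\delta}$. Hence $\|a^{iy-\delta}\|_q\le Cq^*\varepsilon^{-\delta}$, and it remains to let $\delta\to0$.
\end{proof}

\noindent
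Given two generators $A$ and $B$, and $\varepsilon,\lambda>0$, consider the sub-Markov operators $J=\lambda(\lambda+A)^{-1}$ and $K=\lambda(\lambda+B)^{-1}$, and set
\begin{align}\label{eq:yosida}
A_\lambda=\lambda(I-J),\qquad B_\lambda=\lambda(I-K),\qquad a=\varepsilon I+A_\lambda,\qquad b=\varepsilon I+B_\lambda.
\end{align}
Then $a$ and $b$ are elementary. They commute if $A$ and $B$ do, and $a$ is self-adjoint on $L^2$ if $A$ is.

\begin{lem}\label{lem:reduction}
Let $A$ and $B$ be generators, and let $a$ and $b$ be given by \eqref{eq:yosida}.

(i) Let $r\in[1,+\infty)$. If $\cD_r(A)\subset\cD_r(B)$ and $\|Bf\|_r\le\|Af\|_r$ for all $f\in\cD_r(A)$, then $\|ba^{-1}\|_r\le7$.

(ii) Let $p\in(1,+\infty)$. If $\|ba^{-1}\|_p\le N$ for all $\varepsilon,\lambda>0$, then $\cD_p(A)\subset\cD_p(B)$ and $\|Bf\|_p\le N\|Af\|_p$ for all $f\in\cD_p(A)$.
\end{lem}

\begin{proof}
Recall that $A_\lambda=AJ$, and that $A_\lambda=JA$ on the domain of $A$. The same holds for $B$.

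(i) For $f\in L^r$, write $f=Jf+\lambda^{-1}A_\lambda f$. Then $B_\lambda f=KBJf+(I-K)A_\lambda f$, so that
\begin{align*}
\|B_\lambda f\|_r\le\|AJf\|_r+2\|A_\lambda f\|_r=3\|A_\lambda f\|_r.
\end{align*}
Since $\|\varepsilon a^{-1}\|_r\le1$ and $A_\lambda a^{-1}=I-\varepsilon a^{-1}$, it follows that $\|ba^{-1}\|_r\le1+3\cdot2$.

(ii) Let $f\in\cD_p(A)$. Letting $\varepsilon\to0$ in $\|bf\|_p\le N\|af\|_p$ gives
\begin{align*}
\|BKf\|_p\le N\|JAf\|_p\le N\|Af\|_p.
\end{align*}
As $\lambda\to+\infty$, $Kf$ tends to $f$ in $L^p$, while $BKf$ converges weakly along a subsequence, by reflexivity. The graph of $B$ is weakly closed, and the result follows.
\end{proof}

\section{The General Case}\label{sec:general}

\begin{thm}\label{thm:general}
Let $A$ and $B$ be commuting generators, and let $\kappa>0$. Assume that, for some $r\in[1,+\infty)$,
\begin{align}\label{eq:hyp}
\cD_r(A)\subset\cD_r(B)\quad\text{and}\quad\|Bf\|_r\le\kappa\|Af\|_r,\qquad f\in\cD_r(A).
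\end{align}
Then, for all $p\in(1,+\infty)$, $\cD_p(A)\subset\cD_p(B)$ and
\begin{align*}
\|Bf\|_p\le C\kappa\,(p^*)^4\,\|Af\|_p,\qquad f\in\cD_p(A).
\end{align*}
\end{thm}

\begin{proof}
Replacing $B$ by $B/\kappa$, assume that $\kappa=1$. Let $a$ and $b$ be given by \eqref{eq:yosida}, and let $M=ba^{-1}$. By Lemma~\ref{lem:reduction}, $\|M\|_r\le7$, and it is enough to prove that $\|M\|_p\le C(p^*)^4$.

\medskip\noindent
\textit{Step 1}: An analytic family. Let $\varrho=1/14$. For $|z|\le\varrho$, define on $L^r$
\begin{align*}
\Lambda(z)=\sum_{n\ge1}\frac{(-1)^{n-1}}{n}z^nM^n,\qquad F(z)=\exp(i\Lambda(z)).
\end{align*}
The function $F$ is holomorphic near this closed disc, and $F'(0)=iM$. Since $\|\Lambda(z)\|_r\le\log2$,
\begin{align}\label{eq:disc}
\|F(z)\|_r\le2,\qquad|z|\le\varrho.
\end{align}
Now let $z\in[0,\varrho]$. The generator
\begin{align*}
a+zb=(1+z)\varepsilon I+(1+z)\lambda\left(I-\frac{J+zK}{1+z}\right)
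\end{align*}
is elementary. Since $a$ and $b$ commute, \eqref{eq:log} gives, on $L^r$,
\begin{align*}
\frac{d}{dz}\log(a+zb)=\int_0^{+\infty}b(s+a+zb)^{-2}ds=b(a+zb)^{-1}=M(I+zM)^{-1}=\Lambda'(z).
\end{align*}
Hence $\Lambda(z)=\log(a+zb)-\log a$, and so $F(z)=(a+zb)^{i}a^{-i}$. By Lemma~\ref{lem:bip},
\begin{align}\label{eq:slit}
\|F(z)\|_q\le C(q^*)^2,\qquad z\in[0,\varrho],\quad q\in(1,+\infty).
\end{align}

\medskip\noindent
\textit{Step 2}: Interpolation on the slit disc. On the strip $0\le\re\zeta\le1$, let
\begin{align*}
z(\zeta)=-\varrho\tan^2\left(\frac{\pi\zeta}{4}\right).
\end{align*}
The identity $|\tan(x+iy)|^2=(\sin^2x+\sinh^2y)/(\cos^2x+\sinh^2y)$ shows that $|z(\zeta)|\le\varrho$ on the strip. Moreover, $z(iy)=\varrho\tanh^2(\pi y/4)\in[0,\varrho]$ for all $y\in\bbr$. Thus $\zeta\mapsto F(z(\zeta))$ is a bounded analytic family of operators on $L^r$, which satisfies \eqref{eq:slit} on the line $\re\zeta=0$ and \eqref{eq:disc} on the line $\re\zeta=1$.

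Let $0\le\theta\le1/(2p^*)$, and define $q$ by
\begin{align}\label{eq:q}
\frac1p=\frac{1-\theta}{q}+\frac\theta r.
\end{align}
Both $1/q$ and $1-1/q$ are at least $1/p^*-\theta\ge1/(2p^*)$. Hence $q\in(1,+\infty)$ and $q^*\le2p^*$. Stein's interpolation theorem therefore gives
\begin{align}\label{eq:interp}
\|F(z(\zeta))\|_p\le C(p^*)^2,\qquad0\le\re\zeta\le\frac1{2p^*}.
\end{align}

\medskip\noindent
\textit{Step 3}: Cauchy's formula. Let $\tau=1/(4p^*)\le1/8$, and let $|z|=\varrho\tau^2$. Write $z=-\varrho w^2$, with $|w|=\tau$ and $\re w\ge0$. Then $z=z(\zeta)$, where
\begin{align*}
\zeta=\frac4\pi\arctan w=\frac4\pi\int_0^1\frac{w}{1+s^2w^2}\,ds.
\end{align*}
The integrand has a non-negative real part, and its modulus is at most $\tau/(1-\tau^2)$. Thus $0\le\re\zeta\le2\tau$, and \eqref{eq:interp} applies at every point of the circle $|z|=\varrho\tau^2$. For simple functions $f$ and $g$, Cauchy's inequality for the derivative of $z\mapsto\langle F(z)f;g\rangle_m$ at the origin yields
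\begin{align*}
|\langle Mf;g\rangle_m|\le\frac{C(p^*)^2}{\varrho\tau^2}\,\|f\|_p\|g\|_{p/(p-1)}.
\end{align*}
Hence $\|M\|_p\le C(p^*)^4$.
\end{proof}

\noindent
For a generator $A$, let $A^*$ denote the generator of the adjoint semigroup, which also acts on every $L^p$.

\begin{cor}\label{cor:normal}
Let $A$ be a generator which is normal on $L^2$. Then, for all $p\in(1,+\infty)$, $\cD_p(A)=\cD_p(A^*)$ and $\|A^*f\|_p\le C(p^*)^4\|Af\|_p$ on this domain.
\end{cor}

\begin{proof}
By the spectral theorem, $A$ and $A^*$ commute, $\cD_2(A)=\cD_2(A^*)$ and $\|Af\|_2=\|A^*f\|_2$. Apply Theorem~\ref{thm:general} to $(A,A^*)$ and to $(A^*,A)$.
\end{proof}

\begin{rem}\label{rem:commute}
Commutation cannot be dropped from Theorem~\ref{thm:general}. On $\bbr^2$, let $B=(-\Delta)^{1/2}$ and $A=(-\operatorname{div}(\mathbf a\nabla))^{1/2}$, where $\mathbf a$ is real, symmetric, bounded and uniformly elliptic. Then \eqref{eq:hyp} holds with $r=2$. However, for each $p>2$, an example of Kenig (see \cite[Chapter 4]{AT98}) provides an $\mathbf a$ for which the inequality fails on $L^p$.
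\end{rem}

\begin{rem}\label{rem:weak}
It is proved in \cite{BHV} that $B(A+B)^{-1}$ is of weak type $(1,1)$, with constant $1$, whenever $A$ and $B$ are commuting self-adjoint generators. In contrast, Theorem~\ref{thm:general} has no weak type endpoint, even for symmetric convolution semigroups. Let $X=\{-1,1\}^n$ with the uniform probability measure, let $E_j$ be the average in the $j$-th coordinate, and let
\begin{align*}
A=\sum_{j=1}^n(I-E_j),\qquad B=I-E_1\cdots E_n.
\end{align*}
Then \eqref{eq:hyp} holds with $r=2$ and $\kappa=1$. The function $f(x)=\int_0^{+\infty}\big(\prod_j(1+e^{-t}x_j)-1\big)dt$ satisfies $Bf=f$ and $Af=\prod_j(1+x_j)-1$, so that $\|Af\|_1\le2$. On the set $\{\sum_jx_j\le0\}$, which has measure at least $1/2$,
\begin{align*}
\prod_{j=1}^n(1+e^{-t}x_j)\le(1-e^{-2t})^{n/2}\le\exp\left(-\frac{ne^{-2t}}{2}\right),
\end{align*}
and therefore $Bf\le-\frac16\log n$ there.
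\end{rem}

\section{The Symmetric Case}\label{sec:sym}
\noindent
The optimal dependence on $p$ comes from a bilinear estimate. It does not require commutation, and it only assumes an inequality between the forms of the two generators, rather than between their jump kernels.

\begin{prop}\label{prop:bilinear}
Let $a$ and $b$ be elementary generators, with $a$ self-adjoint on $L^2$, and let $\cE(h)=\langle ah;h\rangle_m$. Assume that, for all real-valued $h,k\in L^2$,
\begin{align}\label{eq:form}
|\langle bh;k\rangle_m|\le\kappa\,\cE(h)^{1/2}\cE(k)^{1/2}.
\end{align}
Then, for all $p\in(1,+\infty)$, $q=p/(p-1)$, and all real-valued $f\in L^q$ and $g\in L^p$,
\begin{align*}
\int_0^{+\infty}\left|\langle be^{-ta}f;e^{-ta}g\rangle_m\right|dt\le90\,\kappa\,p^*\|f\|_q\|g\|_p.
\end{align*}
\end{prop}

\begin{proof}
Since $b^*$ is elementary and satisfies \eqref{eq:form}, we may assume that $p\ge2$. Let $\gamma\in[0,1)$ and the functions $\Phi=(\Phi_1,\Phi_2)$, $R$, $\Theta$ and $\beta$ on $\bbr^2$ be those of Lemma~\ref{lem:pointwise} in the Appendix. We use the same letters for their compositions with a pair $(f,g)$, and we write $\cE(\Phi)=\cE(\Phi_1)+\cE(\Phi_2)$. Steps 1 and 2 establish that, for all real-valued $(f,g)\in L^q\times L^p$,
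\begin{align}
|\langle bf;g\rangle_m|&\le6\kappa\,\cE(\Phi),\label{eq:upper}\\
\cE(\Phi)&\le2\langle af;\partial_u\beta\rangle_m+2\langle ag;\partial_v\beta\rangle_m.\label{eq:lower}
\end{align}
By the growth bounds of Lemma~\ref{lem:pointwise}, $\Phi_1,\Phi_2\in L^2$, $\partial_u\beta\in L^p$ and $\partial_v\beta\in L^q$ depend continuously on $(f,g)\in L^q\times L^p$. It is thus enough to prove \eqref{eq:upper} and \eqref{eq:lower} when $f$ and $g$ are constant on each of the disjoint sets $X_1,\dots,X_n$ of finite measure and vanish elsewhere.

\medskip\noindent
\textit{Step 1}: Discrete representation. Let $c$ be an elementary generator. Absorbing $\varepsilon$, write $c=\lambda(I-T)$ with $T$ sub-Markov. For $i,j\in\{1,\dots,n\}$, let
\begin{align*}
J^c_{ij}=\lambda\int_{X_i}T\mathbf 1_{X_j}\,dm,\qquad J^c_{i0}=\lambda m(X_i)-\sum_{j=1}^nJ^c_{ij},\qquad J^c_{0j}=\lambda m(X_j)-\sum_{i=1}^nJ^c_{ij},
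\end{align*}
and let $J^c_{00}=0$. These numbers are non-negative, because $T$ contracts $L^\infty$ and $L^1$. For $i\ge1$, the $i$-th row and the $i$-th column both have sum $\lambda m(X_i)$. Let $h$ and $k$ take the real values $h_i$ and $k_i$ on $X_i$ and vanish elsewhere, and set $h_0=k_0=0$. Then
\begin{align}\label{eq:discrete}
\langle ch;k\rangle_m=\sum_{i,j=0}^nJ^c_{ij}(h_i-h_j)k_i,\qquad\langle ch;h\rangle_m=\frac12\sum_{i,j=0}^nJ^c_{ij}(h_i-h_j)^2.
\end{align}
The matrix $J^a$ is symmetric, so that
\begin{align}\label{eq:discretesym}
\langle ah;k\rangle_m=\frac12\sum_{i,j=0}^nJ^a_{ij}(h_i-h_j)(k_i-k_j).
\end{align}

\medskip\noindent
\textit{Step 2}: Proof of \eqref{eq:upper} and \eqref{eq:lower}. Apply Lemma~\ref{lem:pointwise}(ii) to the points $(f_i,g_i)$ and $(f_j,g_j)$, multiply by $J^b_{ij}$ and sum. By \eqref{eq:discrete},
\begin{align*}
\left|\langle bf;g\rangle_m-\langle b\Phi_1;\Phi_2\rangle_m-\gamma\langle bR;\Theta\rangle_m\right|\le4\langle b\Phi_1;\Phi_1\rangle_m+4\langle b\Phi_2;\Phi_2\rangle_m.
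\end{align*}
All the functions to which $b$ is applied in the last four pairings belong to $L^2$, so \eqref{eq:form} is available. Moreover, Lemma~\ref{lem:pointwise}(i) and \eqref{eq:discretesym} give $\cE(R)\le\cE(\Phi)$ and $\cE(\Theta)\le\cE(\Phi)$. Hence
\begin{align*}
|\langle bf;g\rangle_m|\le\kappa\left(\tfrac12+1+4\right)\cE(\Phi),
\end{align*}
which proves \eqref{eq:upper}. Similarly, \eqref{eq:lower} follows by summing \eqref{eq:monotone} against $J^a_{ij}$ and using \eqref{eq:discretesym}.

\medskip\noindent
\textit{Step 3}: The heat flow. Assume that $\|f\|_q=\|g\|_p=1$, and let $f_t=e^{-ta}f$ and $g_t=e^{-ta}g$. By Lemma~\ref{lem:pointwise}(iii), the functional $(f,g)\mapsto\int\beta(f,g)\,dm$ is continuously differentiable on $L^q\times L^p$. Applying \eqref{eq:upper} and \eqref{eq:lower} to $(f_t,g_t)$ gives
\begin{align*}
|\langle bf_t;g_t\rangle_m|\le-12\kappa\,\frac{d}{dt}\int_X\beta(f_t,g_t)\,dm.
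\end{align*}
Since $\beta\ge0$, the integral over $t\in(0,+\infty)$ of the left-hand side is at most
\begin{align*}
12\kappa\int_X\beta(f,g)\,dm\le12\kappa(6p+3)\le90\kappa p.
\end{align*}
\end{proof}

\begin{thm}\label{thm:sym}
Let $A$ and $B$ be commuting generators, with $A$ self-adjoint on $L^2$, and assume that \eqref{eq:hyp} holds with $r=2$. Then, for all $p\in(1,+\infty)$, $\cD_p(A)\subset\cD_p(B)$ and
\begin{align*}
\|Bf\|_p\le C\kappa\,p^*\,\|Af\|_p,\qquad f\in\cD_p(A).
\end{align*}
\end{thm}

\begin{proof}
Assume that $\kappa=1$, let $a$ and $b$ be given by \eqref{eq:yosida}, and let $M=ba^{-1}$. By Lemma~\ref{lem:reduction}(i), $\|M\|_2\le7$. Since $M$ commutes with the positive self-adjoint operator $a$,
\begin{align*}
\langle bh;k\rangle_m=\langle Ma^{1/2}h;a^{1/2}k\rangle_m,
\end{align*}
and \eqref{eq:form} holds with the constant $7$. For the same reason,
\begin{align*}
\langle Mf;g\rangle_m=2\int_0^{+\infty}\langle be^{-2ta}f;g\rangle_m\,dt=2\int_0^{+\infty}\langle be^{-ta}f;e^{-ta}g\rangle_m\,dt.
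\end{align*}
Proposition~\ref{prop:bilinear}, applied to real and imaginary parts, gives $\|M\|_p\le Cp^*$ for all $p\in(1,+\infty)$. Lemma~\ref{lem:reduction}(ii) finishes the proof.
\end{proof}

\section{The L\'evy Case}\label{sec:levy}
\noindent
A \emph{L\'evy exponent} is a continuous negative definite function $\psi:\bbr^d\to\mathbb C$. Equivalently, for all $t\ge0$,
\begin{align*}
e^{-t\psi(\xi)}=\int_{\bbr^d}e^{i\langle\xi;y\rangle}\mu_t(dy),
\end{align*}
where $(\mu_t)_{t\ge0}$ is a weakly continuous convolution semigroup of non-negative measures of mass at most $1$. The operators $f\mapsto\int f(\cdot+y)\mu_t(dy)$ form a sub-Markov semigroup on $(\bbr^d,dx)$, whose generator is denoted by $\psi(D)$. On $L^2$, it acts on the Fourier side as the multiplication by $\psi$. Recall that $\re\psi\ge0$, that $\psi^s$ is a L\'evy exponent for $s\in(0,1]$, and that the zero set of $\psi$ is either empty or a closed subgroup of $\bbr^d$.

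Let $\|h\|_{M_p}$ be the norm of $h$ as a Fourier multiplier on $L^p(\bbr^d,dx)$. If $h_n\to h$ almost everywhere, then $\|h\|_{M_p}\le\liminf_n\|h_n\|_{M_p}$.

\begin{thm}\label{thm:levy}
Let $\phi$ and $\psi$ be L\'evy exponents on $\bbr^d$ such that $|\phi|\le\kappa|\psi|$, and set $\phi/\psi=0$ where $\psi=0$. Then, for all $p\in(1,+\infty)$, $\cD_p(\psi(D))\subset\cD_p(\phi(D))$, the inequality in \eqref{eq:main} holds on $\cD_p(\psi(D))$, and
\begin{align*}
\left\|\frac\phi\psi\right\|_{M_p}\le C\kappa\,(p^*)^4.
\end{align*}
If $\psi$ is real-valued, then $(p^*)^4$ can be replaced by $p^*$ in both inequalities.

Conversely, if two L\'evy exponents are such that $A=\psi(D)$ and $B=\phi(D)$ satisfy \eqref{eq:hyp} for some $r\in[1,+\infty)$, then $|\phi|\le C\kappa|\psi|$.
\end{thm}

\begin{proof}
The generators $A=\psi(D)$ and $B=\phi(D)$ commute, and $A$ is self-adjoint when $\psi$ is real-valued. By Plancherel's theorem, $|\phi|\le\kappa|\psi|$ is equivalent to \eqref{eq:hyp} with $r=2$. Theorems~\ref{thm:general} and~\ref{thm:sym} thus give $\|Bf\|_p\le N\|Af\|_p$, with $N=C\kappa(p^*)^4$ and $N=C\kappa p^*$ respectively. Since $\|A(\varepsilon+A)^{-1}\|_p\le2$, it follows that $\|\phi/(\varepsilon+\psi)\|_{M_p}\le2N$, and it remains to let $\varepsilon\to0$. The converse is Theorem~\ref{thm:general} with $p=2$.
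\end{proof}

\begin{rem}\label{rem:BB}
The order $p^*$ is optimal. For $d=1$, $\psi(\xi)=|\xi|$ and $\phi(\xi)=-i\xi$, the quotient is the symbol of the Hilbert transform, whose norm is $\cot(\pi/(2p^*))\ge p^*/2$ by \cite{Pi72}. We do not know whether this order is also valid for complex-valued $\psi$.

The multipliers of \cite{BB07,BBB11} have a real-valued L\'evy exponent $\psi$ as their denominator. Their numerator is obtained by multiplying the L\'evy measure and the Gaussian part of $\psi$ by bounded functions. They are therefore linear combinations of four quotients covered by Theorem~\ref{thm:levy}. For this subclass, the sharp constant $p^*-1$ is obtained there, and the weak type $(1,1)$ is proved in \cite{BHV}.
\end{rem}

\noindent
Quotients can be replaced by arbitrary products of real powers, taken with the principal branch. The short proof below also gives the qualitative part of Theorem~\ref{thm:levy}, but with a constant which grows faster than exponentially in $p^*$.

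\begin{thm}\label{thm:products}
Let $\psi_1,\dots,\psi_n$ be L\'evy exponents on $\bbr^d$, none of them identically zero, and let $s_1,\dots,s_n\in\bbr$. If $h=\psi_1^{s_1}\cdots\psi_n^{s_n}$ is essentially bounded, then, for all $p\in(1,+\infty)$,
\begin{align*}
\|h\|_{M_p}\le C_{p,s_1,\dots,s_n}\|h\|_\infty,
\end{align*}
with a constant which depends neither on $d$ nor on the exponents.
\end{thm}

\begin{proof}
Each $\psi_j$ is non-zero almost everywhere. Apply Lemma~\ref{lem:bip} to the elementary generator with symbol $\varepsilon+\lambda\psi_j/(\lambda+\psi_j)$, and let $\varepsilon\to0$ and $\lambda\to+\infty$. This gives $\|\psi_j^{iy}\|_{M_q}\le Cq^*$ for $|y|\le1$, and hence $\|\psi_j^{iy}\|_{M_q}\le(Cq^*)^{1+|y|}$ for all $y\in\bbr$.

Let $S=\sum_j|s_j|$. For $0\le\re\zeta\le1$, define
\begin{align*}
h_\zeta=\exp\bigg(\zeta\Big(\sum_{j=1}^ns_j\log\psi_j-\log\|h\|_\infty\Big)\bigg).
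\end{align*}
Then $\|h_\zeta\|_{M_2}\le e^{\pi S|\im\zeta|/2}$ on the whole strip, and $\|h_{iy}\|_{M_q}\le(Cq^*)^{n+S|y|}$. Let $k=\lceil2p^*\rceil$, and define $q$ by \eqref{eq:q} with $r=2$ and $\theta=1/k$. Stein's interpolation theorem bounds $\|h_{1/k}\|_{M_p}$ in terms of $p$, $n$ and $S$. Finally, $h=\|h\|_\infty(h_{1/k})^k$.
\end{proof}

\noindent
For a real-valued L\'evy exponent $\psi$ and $s\in\bbr$, let $H^{\psi,s}_p$ be the Bessel potential space of Farkas, Jacob and Schilling \cite{FJS01} (see also \cite[Section 3.3]{J02}), whose norm is $\|(I+\psi(D))^{s/2}f\|_p$. It is shown there that $H^{\psi,s}_p$ embeds continuously in $H^{\phi,t}_p$ if and only if $(1+\phi)^{t/2}(1+\psi)^{-s/2}$ is a multiplier on $L^p$. Since multipliers are bounded functions, Theorem~\ref{thm:products} turns this criterion into a pointwise one.

\begin{cor}\label{cor:bessel}
Let $\phi$ and $\psi$ be real-valued L\'evy exponents, let $s,t\in\bbr$ and let $p\in(1,+\infty)$. Then $H^{\psi,s}_p$ embeds continuously in $H^{\phi,t}_p$ if and only if $(1+\phi)^t(1+\psi)^{-s}$ is bounded. In particular, the scale $(H^{\psi,s}_p)_{s\in\bbr}$ depends on $1+\psi$ only up to pointwise comparability.
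\end{cor}

\noindent
We now consider evolution equations. Let $(\psi_t)_{t\in\bbr}$ be L\'evy exponents, jointly measurable in $(t,\xi)$, such that $t\mapsto\sup_{\|\xi\|\le1}|\psi_t(\xi)|$ is locally integrable. For $s\le t$, $\int_s^t\psi_\tau\,d\tau$ is a L\'evy exponent. Let $P_{s,t}$ be the sub-Markov convolution operator with symbol $\exp(-\int_s^t\psi_\tau\,d\tau)$. For $\varepsilon>0$ and $f\in L^p(\bbr^{1+d})$, the (mild) solution of
\begin{align}\label{eq:pde}
\partial_tu+\psi_t(D)u+\varepsilon u=f
\end{align}
is $u(t)=\int_{-\infty}^te^{-\varepsilon(t-s)}P_{s,t}f(s)\,ds$.

\begin{thm}\label{thm:parabolic}
Let $\phi$ be a L\'evy exponent on $\bbr^d$ such that, whenever $\phi(\xi)\ne0$,
\begin{align}\label{eq:elliptic}
|\phi(\xi)|\int_0^{+\infty}\sup_{s\in\bbr}\exp\left(-\int_s^{s+h}\re\psi_t(\xi)\,dt\right)dh\le\kappa.
\end{align}
Then, for all $p\in(1,+\infty)$, all $\varepsilon>0$ and all $f\in L^p(\bbr^{1+d})$, the solution of \eqref{eq:pde} satisfies
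\begin{align*}
\|\phi(D)u\|_{L^p(\bbr^{1+d})}\le C\kappa\,(p^*)^4\,\|f\|_{L^p(\bbr^{1+d})}.
\end{align*}
\end{thm}

\begin{proof}
For $h\ge0$, let $(Q_hf)(t)=P_{t-h,t}f(t-h)$. This is a semigroup of sub-Markov operators on $\bbr^{1+d}$. It is strongly continuous on $L^2$, by Plancherel's theorem in the space variable and dominated convergence. Its generator $A$ commutes with $B=\phi(D)$, acting in the space variable, and $u=(\varepsilon+A)^{-1}f$.

Plancherel's theorem in the space variable, Young's inequality in the time variable and \eqref{eq:elliptic} give $\|B(\varepsilon+A)^{-1}\|_2\le\kappa$. Letting $\varepsilon\to0$ yields \eqref{eq:hyp} with $r=2$. Theorem~\ref{thm:general} then applies, and $\|Au\|_p\le2\|f\|_p$.
\end{proof}

\begin{rem}\label{rem:parabolic}
Condition \eqref{eq:elliptic} holds as soon as $|\phi|\le\kappa\re\psi_t$ for all $t$. If, in addition, $|\psi_t|\le\kappa'|\phi|$, then Theorem~\ref{thm:levy}, applied at each fixed time, bounds $\psi_t(D)u$ and thus $\partial_tu$ in $L^p(\bbr^{1+d})$. Maximal regularity therefore holds for L\'evy triplets which are merely measurable in time, under a two-sided bound on their symbols. The earlier results known to us, such as \cite{Z13,MP17,KKK19}, also require a lower bound on the L\'evy measures themselves or a scaling condition.
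\end{rem}

\section{The Stable Cases}\label{sec:stable}
\noindent
We follow the notations of \cite{AH}. Let $\alpha\in(1,2)$, and let $\mu_\alpha$ be a non-degenerate symmetric $\alpha$-stable probability measure on $\bbr^d$, with L\'evy measure $\nu_\alpha$ and characteristic function $e^{-\psi_\alpha}$, where
\begin{align*}
\psi_\alpha(\xi)=\int_{\mathbb S^{d-1}}|\langle\xi;y\rangle|^\alpha\lambda_1(dy).
\end{align*}
Let $\mathcal A_\alpha=-\psi_\alpha(D)$, and let
\begin{align*}
D^{\alpha-1}f(x)=\int_{\bbr^d}(f(x+u)-f(x))\,u\,\nu_\alpha(du)
\end{align*}
be the fractional gradient, whose symbol is $i\nabla\psi_\alpha$. The function $\sigma=\psi_\alpha^{1/\alpha}$ is both a norm and a real-valued L\'evy exponent. Let $\sigma_*$ be its dual norm, and let $c_-$ and $c_+$ be its minimum and its maximum on $\mathbb S^{d-1}$.

\begin{cor}\label{cor:stable}
For all $p\in(1,+\infty)$, all real-valued $f\in\mathcal S(\bbr^d)$ and all $e,e'\in\bbr^d$,
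\begin{align}
\frac{c_-}{C(p^*)^2}\big\|\|\nabla f\|\big\|_p\le\|(-\mathcal A_\alpha)^{\frac1\alpha}f\|_p&\le C(p^*)^2c_+\big\|\|\nabla f\|\big\|_p,\label{eq:gradient}\\
\|(-\mathcal A_\alpha)^{\frac{\alpha-1}\alpha}f\|_p&\le\frac{C(p^*)^2}{c_-}\big\|\|D^{\alpha-1}f\|\big\|_p,\label{eq:reverse}\\
\|\langle e;D^{\alpha-1}\partial_{e'}f\rangle\|_p&\le C(p^*)^2\sigma(e)\sigma_*(e')\|\mathcal A_\alpha f\|_p.\label{eq:CZ}
\end{align}
\end{cor}

\begin{proof}
Let $\mathcal R_j$ be the Riesz transform with symbol $-i\xi_j/\|\xi\|$. By \cite{BW95} and duality, the maps $f\mapsto(\mathcal R_jf)_j$ and $(F_j)_j\mapsto\sum_j\mathcal R_jF_j$ have norm at most $2(p^*-1)$ between $L^p$ and $L^p(\ell^2)$. Hence the norms of $\|\nabla f\|$ and of $(-\Delta)^{1/2}f$ in $L^p$ agree up to this factor. By Theorem~\ref{thm:levy}, the multipliers $\|\xi\|/\sigma(\xi)$ and $\sigma(\xi)/\|\xi\|$ have norms at most $Cp^*/c_-$ and $Cp^*c_+$. This proves \eqref{eq:gradient}. Next, Euler's identity gives
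\begin{align*}
\alpha\,\psi_\alpha(\xi)^{\frac{\alpha-1}{\alpha}}=\frac{\|\xi\|}{\sigma(\xi)}\sum_{j=1}^d\frac{-i\xi_j}{\|\xi\|}\,i\partial_j\psi_\alpha(\xi),
\end{align*}
from which \eqref{eq:reverse} follows.

Finally, the symbol of $\langle e;D^{\alpha-1}\partial_{e'}\rangle$, divided by $\psi_\alpha$, is
\begin{align*}
-\alpha\,\partial_e\sigma(\xi)\,\frac{\langle e';\xi\rangle}{\sigma(\xi)}.
\end{align*}
Since $-i\langle e';\xi\rangle$ is a L\'evy exponent, the last factor has norm at most $Cp^*\sigma_*(e')$, by Theorem~\ref{thm:levy}. For $\partial_e\sigma$, we use the method of rotations, as in \cite{AH}. If $Z$ has law $\mu_\alpha$, then $\bbe|\langle\xi;Z\rangle|=c_\alpha\sigma(\xi)$, where $c_\alpha>0$ depends only on $\alpha$. Thus $c_\alpha\partial_e\sigma(\xi)=\bbe\big(\langle e;Z\rangle\sgn\langle\xi;Z\rangle\big)$ is an average of symbols of directional Hilbert transforms, and $\|\partial_e\sigma\|_{M_p}\le\sigma(e)\cot(\pi/(2p^*))$. This proves \eqref{eq:CZ}.
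\end{proof}

\begin{rem}
In \cite{AH}, the counterparts of the left inequality in \eqref{eq:gradient} and of \eqref{eq:reverse} carry the factor $\int\|\nabla p_\alpha\|\,dx$, where $p_\alpha$ is the density of $\mu_\alpha$, and the constant in the counterpart of \eqref{eq:CZ} depends on $d$. Here the constants depend neither on $d$ nor on $\alpha$, and they involve the spectral measure only through the norm $\sigma$. For instance, for the product measure, $\psi_\alpha(\xi)=\frac12\sum_j|\xi_j|^\alpha$ and $c_-=2^{-1/\alpha}$ in every dimension.
\end{rem}

\noindent
The next corollary concerns the kinetic equation driven by $\mu_\alpha$. This gain of regularity goes back to Bouchut \cite{Bo02}. For non-local operators on $L^p$ it is proved in \cite{CZ18}, with constants which depend on the dimension and on the ellipticity.

\begin{cor}\label{cor:kinetic}
Let $p\in(1,+\infty)$, $\varepsilon>0$ and $f\in L^p(\bbr^{1+2d})$. The mild solution $u(t,x,v)$ of
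\begin{align*}
\partial_tu+\langle v;\nabla_xu\rangle+\psi_\alpha(D_v)u+\varepsilon u=f
\end{align*}
satisfies $\|\psi_\alpha(D_x)^{1/(1+\alpha)}u\|_p\le C(p^*)^4\|f\|_p$.
\end{cor}

\begin{proof}
The substitution $u(t,x,v)=U(t,x-tv,v)$ preserves the $L^p$-norms and commutes with the translations in $x$. It turns the equation into \eqref{eq:pde} on $\bbr^{1+2d}$, with $\psi_t(\xi,\eta)=\psi_\alpha(\eta-t\xi)$. For all $y_1,y_2,s\in\bbr$,
\begin{align*}
\int_s^{s+h}|y_1-ty_2|^\alpha dt\ge\frac{|y_2|^\alpha h^{1+\alpha}}{2^\alpha(1+\alpha)}.
\end{align*}
Integrating against $\lambda_1$ gives $\int_s^{s+h}\psi_t(\xi,\eta)\,dt\ge h^{1+\alpha}\psi_\alpha(\xi)/12$. Hence \eqref{eq:elliptic} holds with $\phi(\xi,\eta)=\psi_\alpha(\xi)^{1/(1+\alpha)}$ and $\kappa=12$.
\end{proof}

\noindent
To finish, let $-\mathcal L^\alpha$ be the generator, on $(\bbr^d,\mu_\alpha)$, of the stable Ornstein-Uhlenbeck semigroup
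\begin{align*}
P^{\nu_\alpha}_tf(x)=\int_{\bbr^d}f\big(e^{-t}x+(1-e^{-\alpha t})^{1/\alpha}y\big)\mu_\alpha(dy).
\end{align*}
Let $-\mathcal L$ be the generator of the ``carr\'e de Mehler'' semigroup $P^{\nu_\alpha}_{t/\alpha}(P^{\nu_\alpha}_{t/\alpha})^*$. It is proved in the Appendix of \cite{AH} that $\mathcal L^\alpha$ is normal on $L^2(\mu_\alpha)$, and that $\alpha\mathcal L=\mathcal L^\alpha+(\mathcal L^\alpha)^*$ on the intersection of the $L^p(\mu_\alpha)$-domains of these last two operators. Corollary~\ref{cor:normal} identifies this intersection and gives the following dimension-free estimate.

\begin{cor}\label{cor:OU}
For all $p\in(1,+\infty)$, $\cD_p(\mathcal L^\alpha)=\cD_p((\mathcal L^\alpha)^*)\subset\cD_p(\mathcal L)$ and, for all $f\in\cD_p(\mathcal L^\alpha)$,
\begin{align*}
\|(\mathcal L^\alpha)^*f\|_{L^p(\mu_\alpha)}+\|\mathcal Lf\|_{L^p(\mu_\alpha)}\le C(p^*)^4\|\mathcal L^\alpha f\|_{L^p(\mu_\alpha)}.
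\end{align*}
\end{cor}

\section{Appendix}
\noindent
Let $p\in[2,+\infty)$, $q=p/(p-1)$ and $\gamma=1-2/p=2/q-1$. For $w=(u,v)\in\bbr^2\setminus\{0\}$, let
\begin{align*}
R=\max\left(|u|^{q/2},|v|^{p/2}\right),\qquad\Phi=(\Phi_1,\Phi_2)=\left(uR^{-\gamma},vR^{\gamma}\right),\qquad\Theta=\frac{\Phi_1\Phi_2}{R},
\end{align*}
and let these functions vanish at the origin. Let also $\beta=6p|u|^q+|v|^p+\beta_0$, where
\begin{align*}
\beta_0(u,v)=\begin{cases}v^2|u|^{2-q},&|v|^p\le|u|^q,\\[2pt] \frac2p|v|^p+\left(\frac2q-1\right)|u|^q,&|v|^p\ge|u|^q.\end{cases}
\end{align*}
The function $\beta_0$ is the one of Nazarov and Treil \cite{NT96}. Primes denote values at a second point $w'=(u',v')$.

\begin{lem}\label{lem:pointwise}
For all $w,w'\in\bbr^2$, the following statements hold.

(i) $\Phi$ is continuous, $\max(|\Phi_1|,|\Phi_2|)=R$, and both $|R-R'|$ and $|\Theta-\Theta'|$ are at most $\|\Phi-\Phi'\|$.

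(ii) $\left|(u-u')v-(\Phi_1-\Phi_1')\Phi_2-\gamma(R-R')\Theta\right|\le2\|\Phi-\Phi'\|^2$.

(iii) $\beta$ is continuously differentiable, $0\le\beta\le(6p+1)|u|^q+2|v|^p$, and there is a constant $C_p$ such that $|\partial_u\beta|\le C_pR^{2/p}$ and $|\partial_v\beta|\le C_pR^{2/q}$. Moreover,
\begin{align}\label{eq:monotone}
\langle\nabla\beta(w)-\nabla\beta(w');w-w'\rangle\ge\frac12\|\Phi-\Phi'\|^2.
\end{align}
\end{lem}

\begin{proof}
(i) We have $|u|\le R^{1+\gamma}$ and $|v|\le R^{1-\gamma}$, with equality in at least one case. Hence $\max(|\Phi_1|,|\Phi_2|)=R$, which also gives the continuity of $\Phi$ at the origin. It follows that
\begin{align*}
2R=|\Phi_1+\Phi_2|+|\Phi_1-\Phi_2|,\qquad2\Theta=|\Phi_1+\Phi_2|-|\Phi_1-\Phi_2|,
\end{align*}
so that $R$ and $\Theta$ are $1$-Lipschitz functions of $\Phi$.

\medskip\noindent
(ii) The left-hand side vanishes if $\gamma=0$ or if $R=0$. Otherwise, let $t=R'/R$. From $u=\Phi_1R^\gamma$, $u'=\Phi_1'(R')^\gamma$ and $v=\Phi_2R^{-\gamma}$,
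\begin{align*}
(u'-u)v&-(\Phi_1'-\Phi_1)\Phi_2-\gamma(R'-R)\Theta\\
&=(\Phi_1'-\Phi_1)\Phi_2\,(t^\gamma-1)+\Phi_1\Phi_2\left(t^\gamma-1-\gamma(t-1)\right).
\end{align*}
Clearly, $|t^\gamma-1|\le|t-1|$. Comparing the geometric mean $t^\gamma$ with the arithmetic and harmonic means gives
\begin{align*}
0\le1+\gamma(t-1)-t^\gamma\le1+\gamma(t-1)-\frac{t}{\gamma+(1-\gamma)t}=\frac{\gamma(1-\gamma)(t-1)^2}{\gamma+(1-\gamma)t}\le(t-1)^2.
\end{align*}
Since $|\Phi_1|,|\Phi_2|\le R$, the quantity to be estimated is at most $|\Phi_1'-\Phi_1||R'-R|+|R'-R|^2$, and (i) concludes.

\medskip\noindent
(iii) At a non-zero point of the curve $|v|^p=|u|^q$, both expressions for $\beta_0$ have the value $R^2$ and the gradient $((2-q)R^2/u,\,2R^2/v)$. The bounds on $\beta$ and on its derivatives follow from $|u|\le R^{2/q}$ and $|v|\le R^{2/p}$, and they give the continuity of $\nabla\beta$ at the origin.

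Let $\Sigma=\{uv=0\}\cup\{|v|^p=|u|^q\}$. Outside of $\Sigma$, the functions $\beta$ and $\Phi$ are smooth. We claim that, there, their differentials in any direction $(du,dv)$ satisfy
\begin{align}\label{eq:hessian}
d^2\beta\ge\frac12\|d\Phi\|^2.
\end{align}
Let $U=R^{-\gamma}du$ and $V=R^\gamma dv$, and note that $6p\,q(q-1)\ge6$.

Assume first that $|v|^p<|u|^q$. Then $R^\gamma=|u|^{1-q/2}$, and $s=v\sgn(u)|u|^{1-q}$ belongs to $[-1,1]$. We find
\begin{align*}
d\Phi_1=\frac q2U,\qquad d\Phi_2=V+\left(1-\frac q2\right)sU,
\end{align*}
so that $\|d\Phi\|^2\le2(U^2+V^2)$. On the other hand,
\begin{align*}
d^2\beta_0=2V^2+4(2-q)sUV-(2-q)(q-1)s^2U^2\ge V^2-5U^2,
\end{align*}
while $d^2(6p|u|^q)\ge6U^2$ and $d^2(|v|^p)\ge0$. Thus $d^2\beta\ge U^2+V^2$, and \eqref{eq:hessian} holds.

Assume next that $|v|^p>|u|^q$. Then $R^\gamma=|v|^{p/2-1}$, and $s=u\sgn(v)|v|^{1-p}$ belongs to $[-1,1]$. We find
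\begin{align*}
d\Phi_1=U-\left(\frac p2-1\right)sV,\qquad d\Phi_2=\frac p2V,
\end{align*}
so that $\|d\Phi\|^2\le2U^2+\frac34p^2V^2$. In this region $|u|^{q-2}\ge|v|^{2-p}$, and therefore
\begin{align*}
d^2\beta\ge6|u|^{q-2}du^2+(p+2)(p-1)V^2\ge6U^2+p^2V^2.
\end{align*}
This proves \eqref{eq:hessian} in the second case.

Finally, let $w,w'\notin\Sigma$, and let $w_t=w'+t(w-w')$ for $t\in[0,1]$. This segment meets $\Sigma$ in finitely many points. The functions $t\mapsto\langle\nabla\beta(w_t);w-w'\rangle$ and $t\mapsto\Phi(w_t)$ are continuous, and they are smooth away from these points. By \eqref{eq:hessian} and the Cauchy--Schwarz inequality,
\begin{align*}
\langle\nabla\beta(w)-\nabla\beta(w');w-w'\rangle\ge\frac12\int_0^1\left\|\frac{d}{dt}\Phi(w_t)\right\|^2dt\ge\frac12\|\Phi-\Phi'\|^2.
\end{align*}
By continuity, \eqref{eq:monotone} extends to all $w,w'\in\bbr^2$.
\end{proof}

\end{document}
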